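\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate{label=\rm(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newcommand{\zoo}{\{0,1\}}
\newcommand{\degthr}{\deg_{\pm}}
\newcommand{\srank}{\operatorname{rk}_{\pm}}
\newcommand{\AC}{\mathrm{AC}^0}
\DeclareMathOperator{\orth}{orth}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dns}{dns}
\DeclareMathOperator{\pp}{PP}
\DeclareMathOperator{\upp}{UPP}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{P}}

\begin{document}

\title[Threshold Degree and Sign-Rank at Depth 3]{Near-Optimal Lower Bounds on
the Threshold Degree and Sign-Rank of Depth-3 Circuits}
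\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{threshold degree} of a Boolean function $f$ is the least degree of a
real polynomial that has sign $(-1)^{f(x)}$ at every input $x$. The
\emph{sign-rank} of a two-party function $F$ is the least rank of a real matrix
with sign pattern $[(-1)^{F(x,y)}]$. Sherstov and Wu (STOC 2019) showed that
$\AC$ attains threshold degree $\Omega(n^{1-\delta})$ and sign-rank
$\exp(\Omega(n^{1-\delta}))$, using circuits whose depth grows with $1/\delta$.
At depth~$3$, the best known bounds have been their $\Omega(\sqrt n)$ and
$\exp(\Omega(\sqrt n))$.

We prove that depth~$3$ is enough. For every $\delta>0$, we give explicit
monotone circuits of polynomial size, depth~$3$, and constant bottom fan-in with
threshold degree $\Omega(n^{1-\delta})$ and sign-rank
$\exp(\Omega(n^{1-\delta}))$. This is a polynomial improvement at every fixed
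depth $k\geq3$, and no such result is possible at depth~$2$. The same exponent
follows for discrepancy, threshold weight, and threshold density. We also show
that depth-$3$ circuits of size $\exp(O(n^{\delta}))$ reach the asymptotically
maximum values, $\Omega(n)$ and $\exp(\Omega(n))$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{threshold degree} $\degthr(f)$ of a function $f\colon\zoo^n\to\zoo$ is
the least degree of a real polynomial $p$ with $(-1)^{f(x)}p(x)>0$ for all $x$.
Its matrix counterpart is the \emph{sign-rank} $\srank(F)$ of a function
$F\colon\zoo^n\times\zoo^n\to\zoo$, the least rank of a real matrix $M$ with
$(-1)^{F(x,y)}M_{x,y}>0$ for all $x,y$. The two quantities are at most $n$ and
$2^n$, respectively. Upper bounds on them yield learning algorithms~\cite{KS},
and lower bounds apply to threshold circuits~\cite{KP} and to communication with
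unbounded error~\cite{PS}.

Both have been studied closely for $\AC$, the class of polynomial-size,
constant-depth circuits with $\wedge,\vee$ gates of unbounded fan-in. At
depth~$2$ they are far from the maximum, and at large constant depth they come
close to it. We show that the whole transition happens between depths~$2$
and~$3$. The rest of this section reviews earlier bounds, states our results,
and outlines the proof. A circuit family is called \emph{explicit} if its $n$th
member can be constructed in time polynomial in~$n$.

\subsection{Threshold degree of depth-3 circuits}

Table~\ref{tab:deg} traces the history of the problem. Minsky and
Papert~\cite{MP} exhibited a depth-$2$ circuit with threshold degree
$\Omega(n^{1/3})$, and Klivans and Servedio~\cite{KS} proved that
$O(n^{1/3}\log n)$ is an upper bound for that depth. Work of
Sherstov~\cite{She14,She15} and of Bun and Thaler~\cite{BT21} raised the lower
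bound for deeper circuits to roughly $\sqrt n$. Sherstov and Wu~\cite{SW} then
obtained $\tilde\Omega(n^{(k-1)/(k+1)})$ at depth $k$. To our knowledge this has
not been improved for any $k$. It left open whether each fixed depth has its own
exponent strictly below~$1$. Our first theorem answers that question.

\begin{table}[ht]
\begin{tabular}{lll}
\textbf{Depth} & \textbf{Threshold degree} & \textbf{Reference}\\ \hline
$2$ & $\Omega(n^{1/3})$ & Minsky and Papert \cite{MP}\\
$k$ & $\Omega(n^{(k-1)/(2k-1)})$ & Sherstov \cite{She14}\\
$4$ & $\Omega(\sqrt n)$ & Sherstov \cite{She15}\\
$3$ & $\tilde\Omega(\sqrt n)$ & Bun and Thaler \cite{BT21}\\
$k$ & $\tilde\Omega(n^{(k-1)/(k+1)})$ & Sherstov and Wu \cite{SW}\\
$3$ & $\Omega(n^{1-\delta})$, any $\delta>0$ & Theorem \ref{thm:main-deg}\\ \hline
\end{tabular}
\medskip
\caption{Threshold degree lower bounds for polynomial-size circuits.}
\label{tab:deg}
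\end{table}

\begin{thm}\label{thm:main-deg}
For every constant $\delta>0$, there is an explicit family of monotone
AND-OR-AND circuits $f_n\colon\zoo^n\to\zoo$, of polynomial size and constant
bottom fan-in, with
\[
\degthr(f_n)=\Omega(n^{1-\delta}).
\]
\end{thm}

\noindent
By~\cite{KS}, the depth cannot be lowered. The bottom fan-in and the exponent in
the size bound depend on $\delta$, and for the fan-in this is unavoidable.
Indeed, a DNF formula of constant width $w$ can be approximated within
$n^{-O(1)}$ by a polynomial of degree
$\tilde O(n^{w/(w+1)})$~\cite{She20,CFPS}. Adding up such polynomials
sign-represents any conjunction of polynomially many of these formulas.

\subsection{Sign-rank of depth-3 circuits}

A DNF formula with $s$ terms has sign-rank at most $s+1$, so the problem begins
at depth~$3$. Razborov and Sherstov~\cite{RS} proved the first exponential lower
bound, and Table~\ref{tab:rank} lists its successors. The strongest of these are
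again due to Sherstov and Wu~\cite{SW}, and give $\exp(\Omega(\sqrt n))$ at
depth~$3$. Our second theorem improves all of them.

\begin{table}[ht]
\begin{tabular}{lll}
\textbf{Depth} & \textbf{Sign-rank} & \textbf{Reference}\\ \hline
$3$ & $\exp(\Omega(n^{1/3}))$ & Razborov and Sherstov \cite{RS}\\
$3$ & $\exp(\tilde\Omega(n^{2/5}))$ & Bun and Thaler \cite{BT16}\\
$7$ & $\exp(\tilde\Omega(\sqrt n))$ & Bun and Thaler \cite{BT21}\\
$3k$ & $\exp(\tilde\Omega(n^{1-1/(k+1)}))$ & Sherstov and Wu \cite{SW}\\
$3k+1$ & $\exp(\tilde\Omega(n^{1-1/(k+1.5)}))$ & Sherstov and Wu \cite{SW}\\
$3$ & $\exp(\Omega(n^{1-\delta}))$, any $\delta>0$ & Theorem \ref{thm:main-rank}\\ \hline
\end{tabular}
\medskip
\caption{Sign-rank lower bounds for polynomial-size circuits.}
\label{tab:rank}
\end{table}

\begin{thm}\label{thm:main-rank}
For every constant $\delta>0$, there is an explicit family of monotone
AND-OR-AND circuits $F_n\colon\zoo^n\times\zoo^n\to\zoo$, of polynomial size and
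constant bottom fan-in, with
\[
\srank(F_n)=\exp(\Omega(n^{1-\delta})).
\]
\end{thm}

\noindent
The loss of $n^\delta$ can be moved from the lower bound to the circuit size. In
the next theorem the circuits come from the probabilistic method and are not
explicit.

\begin{thm}\label{thm:main-linear}
For every constant $\delta>0$, there are AND-OR-AND circuits
$f_n\colon\zoo^n\to\zoo$ and $F_n\colon\zoo^n\times\zoo^n\to\zoo$, of size
$\exp(O(n^\delta))$ and bottom fan-in $O(n^\delta)$, with
\[
\degthr(f_n)=\Omega(n),\qquad \srank(F_n)=\exp(\Omega(n)).
\]
\end{thm}

\noindent
For comparison, parity needs size $\exp(\Omega(\sqrt n))$ at depth~$3$. We do
not obtain linear threshold degree at polynomial size, and that problem remains
open for every constant depth $k\geq3$.

\subsection{Communication complexity}

Let $R_\epsilon(F)$ be the cost of the best private-coin protocol for $F$ with
error at most $\epsilon$. The complexities of $F$ with \emph{unbounded
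error}~\cite{PS} and \emph{weakly unbounded error}~\cite{BFS} are
\[
\upp(F)=\inf_{\epsilon<1/2}R_\epsilon(F),\qquad
\pp(F)=\inf_{\epsilon<1/2}\Bigl\{R_\epsilon(F)+\log\frac1{1/2-\epsilon}\Bigr\}.
\]
Paturi and Simon~\cite{PS} showed that $\upp(F)\geq\log\srank(F)$, whence:

\begin{cor}
The circuits of Theorem~\ref{thm:main-rank} have
$\upp(F_n)=\Omega(n^{1-\delta})$.
\end{cor}

\noindent
Thus a problem of cost $O(\log n)$ on the second level of the communication
polynomial hierarchy~\cite{BFS} can have nearly maximal unbounded-error
complexity. For weakly unbounded error, our bound extends to the
number-on-the-forehead model.

\begin{thm}\label{thm:main-disc}
Fix a constant $\delta\in(0,1)$. For all $n,\ell\geq2$, there is an explicit
$\ell$-party problem $F\colon(\zoo^n)^\ell\to\zoo$, computed by a monotone
AND-OR-AND circuit of size $n^{O(1)}$ and bottom fan-in $O(\ell)$, with
\[
\disc(F)\leq2\exp\Bigl(-\Omega\Bigl(\frac n{4^\ell\ell^2}\Bigr)^{1-\delta}\Bigr),
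\qquad
\pp(F)=\Omega\Bigl(\frac n{4^\ell\ell^2}\Bigr)^{1-\delta}.
\]
\end{thm}

\subsection{Threshold weight and threshold density}

Consider the ways to sign-represent $f$ by an integer combination of parity
functions. The \emph{threshold density} $\dns(f)$ is the least possible number
of parities, and the \emph{threshold weight} $W(f)$ is the least possible sum of
the absolute values of the coefficients. Bun and Thaler~\cite{BT18} suggested
that threshold weight and related measures may have a ``chasm at depth three,''
jumping from polynomial to $\exp(\Theta(n))$. We confirm this up to a factor of
$n^\delta$ in the exponent.

\begin{cor}\label{cor:main-dns}
For every constant $\delta>0$, there is an explicit family of AND-OR-AND
circuits $g_n\colon\zoo^n\to\zoo$, of polynomial size and constant bottom
fan-in, with $W(g_n)\geq\dns(g_n)=\exp(\Omega(n^{1-\delta}))$.
\end{cor}

\subsection{Previous approaches}

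Bun and Thaler~\cite{BT17} introduced the scheme behind the earlier
near-linear bounds for $\AC$. One replaces each variable by a gadget, which
raises the degree, and then compresses the resulting sparse input. Sherstov and
Wu~\cite{SW} carried this scheme over to threshold degree and sign-rank. Their
gadget is the Minsky--Papert function, which makes no errors but has a large AND
gate on top. Each round therefore adds to the depth.

The work closest to ours in its circuit architecture is that of
Sherstov~\cite{She22}, who constructed constant-width DNF formulas with
\emph{approximate} degree $\Omega(n^{1-\delta})$. In his amplification rounds all
AND gates have constant fan-in, so that constantly many rounds collapse to one
DNF formula. We take this idea from him. His result does not by itself give
large threshold degree. A polynomial-size DNF formula is approximable to error
$\frac12-n^{-O(1)}$ in degree $\tilde O(\sqrt n)$. The usual remedy is a
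conjunction of $s$ independent copies, but that leaves $n/s$ variables per copy
and has threshold degree $\tilde O(\min\{s,n/s\})$.

\subsection{Our approach}

Our circuit is a conjunction of almost $n$ DNF formulas that share their
variables but err almost independently. We analyze it by constructing two
distributions that low-degree polynomials cannot tell apart, a viewpoint
advocated by Bogdanov et al.~\cite{BIVW}.

\subsubsection*{Threshold degree}
The basic object is a randomized encoding of a string $y$ by a slightly longer
string $x$. Every coordinate $i$ of $y$ owns $m$ fixed $k$-tuples of coordinates
of $x$, where $k$ is a constant. A dual polynomial for OR~\cite{Spalek}
chooses a few of these tuples, and their bits are set to~$1$. If $y_i=1$, at
least one tuple is chosen, and if $y_i=0$, usually none is. The result is a Bloom
filter~\cite{Bloom}, decoded by DNF formulas of width $k$. The formulas overlap,
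much as in the Nisan--Wigderson generator~\cite{NW}.

We choose the tuples at random, which gives two properties. First, any small set
$T$ of bits of $x$ depends on polynomially fewer than $|T|$ bits of $y$. This
holds exactly, and no truncation of the dual object is needed. Second, the
decoder produces few false ones, even if an adversary adds ones to $x$, except
with probability $\exp(-n^{1-\delta})$. Both properties survive iteration. After
constantly many rounds, the encodings of $00\ldots0$ and $11\ldots1$ are
indistinguishable in degree $n^{1-\delta}$, while the conjunction of the decoded
bits separates them with exponentially small error. To make the circuit
explicit, we supply the tuples as part of the input, in the spirit of Andreev's
function~\cite{Andreev}.

\subsubsection*{Sign-rank}
Here we need a \emph{smooth} dual object, in the sense of~\cite{SW}. That paper
maintains smoothness through every round. We obtain it once, at the end. After a
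few random ones are added to the encoding of $00\ldots0$, the average of $|p|$
under this distribution controls $\|p\|_\infty$ for every low-degree $p$. A
single use of duality then removes the remaining error and makes the dual object
smooth. The link between smoothness and norm bounds for polynomials goes back
to~\cite{She11b,RS}; see also the recent work of Bun and Juvekar~\cite{BJ}.

\section{Preliminaries}

\subsection{General}

We write $[n]=\{1,\ldots,n\}$ and identify a string $x\in\zoo^n$ with the set
$\{i:x_i=1\}$. Logarithms are to base~$2$. For real functions on $\zoo^n$, put
$\langle\phi,\psi\rangle=\sum_x\phi(x)\psi(x)$, $\|\phi\|_1=\sum_x|\phi(x)|$, and
$\|\phi\|_\infty=\max_x|\phi(x)|$. Probability distributions are treated as real
functions. If $S$ is a sum of independent random variables with values in
$[0,1]$, the Chernoff bounds give
\begin{align}
\Prob[S\geq t]&\leq2^{-t}\qquad\text{for }t\geq6\E S,\label{eq:upper}\\
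\Prob[S\leq\tfrac12\E S]&\leq\exp(-\tfrac18\E S).\label{eq:lower}
\end{align}

\subsection{Boolean functions and circuits}

An \emph{AND-OR-AND circuit} is a conjunction of DNF formulas. Its \emph{bottom
fan-in} is the largest width of these formulas, and it is \emph{monotone} if no
variable is negated. The next fact is a consequence of the distributive law.

\begin{fact}\label{fact:subst}
In a monotone DNF formula of width $w$, replace each variable by a DNF formula
of width at most $w'$ in $n$ variables. The result is equivalent to a DNF
formula of width at most $ww'$ with at most $(2n+1)^{ww'}$ terms. It is monotone
if the substituted formulas are. For constant $w$ and $w'$, it can be computed
in polynomial time.
\end{fact}

\subsection{Sign-representation}

For $\psi\colon\zoo^n\to\mathbb R$, let $\orth\psi$ be the least degree of a
polynomial $p$ with $\langle\psi,p\rangle\neq0$. Equivalently, $\orth\psi$ is
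the least $|S|$ for which $\chi_S(x)=(-1)^{|S\cap x|}$ occurs in the Fourier
expansion of $\psi$. Following~\cite{SW}, the \emph{$\gamma$-smooth threshold
degree} of $f\colon\zoo^n\to\zoo$ is
\[
\degthr(f,\gamma)=\max_\mu\;\orth((-1)^f\mu),
\]
where $\mu$ ranges over the distributions with $\mu\geq\gamma2^{-n}$ everywhere.
If $p$ sign-represents $f$, then $\langle(-1)^f\mu,p\rangle>0$. Hence
$\degthr(f)\geq\degthr(f,\gamma)$. Linear substitutions can raise the degree
without harming smoothness:

\begin{prop}\label{prop:linear}
Let $A\colon\mathbb F_2^M\to\mathbb F_2^N$ be a surjective linear map such that
$|A^{\mathsf T}S|\geq D$ whenever $|S|\geq d$. If $\degthr(f,\gamma)\geq d$,
then $\degthr(f\circ A,\gamma)\geq D$.
\end{prop}

\begin{proof}
Let $\mu$ witness $\degthr(f,\gamma)\geq d$. Then $\mu'(z)=2^{N-M}\mu(Az)$ is a
distribution with $\mu'\geq\gamma2^{-M}$. The function $(-1)^{f\circ A}\mu'$ is
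a linear combination of the characters $\chi_S(Az)=\chi_{A^{\mathsf T}S}(z)$
with $|S|\geq d$.
\end{proof}

\subsection{Discrepancy and sign-rank}

We use two forms of the pattern matrix method~\cite{She11a}. The first rests on
Forster's bound~\cite{Forster}. It is implicit in~\cite{She11b,RS} and is proved
in~\cite[Theorem~A.4]{SW}. The \emph{$L$-pattern matrix} of
$f\colon\zoo^n\to\zoo$ has rows $a\in\zoo^{n\times L}$, columns
$(s,z)\in[L]^n\times\zoo^n$, and entries
\[
(-1)^{f(a_{1,s_1}\oplus z_1,\;\ldots,\;a_{n,s_n}\oplus z_n)}.
\]

\begin{thm}\label{thm:pattern}
If $\degthr(f,\gamma)\geq d$ for some $\gamma,d>0$, then the $L$-pattern matrix
of $f$ has sign-rank at least $\gamma L^{d/2}$.
\end{thm}

The \emph{discrepancy} of an $\ell$-party problem $F$ is
$\disc(F)=\min_\mu\max_\chi|\langle(-1)^F\mu,\chi\rangle|$. Here $\mu$ is a
distribution, and $\chi$ is a product of $\ell$ functions with range $\zoo$, the
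$i$th of which ignores the $i$th argument. One has $\pp(F)\geq\log(2/\disc(F))$;
see~\cite[Section~2.8]{SW}, where the following result
of~\cite[Theorem~5.7]{She14b} is also stated.

\begin{thm}[Sherstov]\label{thm:multiparty}
There is an absolute constant $c>0$ such that for all $f\colon\zoo^n\to\zoo$ and
all $M,\ell$, the $\ell$-party problem
$F=f\circ\mathrm{OR}_M\circ\mathrm{AND}_\ell$ on $(\zoo^{nM})^\ell$ obeys
$\disc(F)\leq(c2^\ell\ell/\sqrt M)^{\degthr(f)/2}$.
\end{thm}

\noindent
The original has NOR in place of OR. The two versions are equivalent because
negating the inputs of $f$ preserves its threshold degree.

\section{Auxiliary results}

This section supplies the gadget for our encoding, and two general lemmas that
turn a pair of nearly separated distributions into a smooth dual object.

\subsection{A dual object for OR}

The following is a variant of \v{S}palek's construction~\cite{Spalek}, with
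fourth powers in place of squares to keep the expected weight constant.

\begin{lem}\label{lem:or}
Let $\Delta\geq8$ be an integer and $m=\Delta^5$. There are distributions
$\lambda_0,\lambda_1$ on subsets $Z\subseteq[m]$, invariant under permutations
of $[m]$, such that:
\begin{enumerate}
\item $\lambda_1(\varnothing)=0$ and $\lambda_0(\varnothing)\geq1-4/\Delta$;
\item $\E|Z|\leq4$ under both distributions;
\item for every $B\subseteq[m]$ with $|B|\leq\Delta$, the event
$Z\cap B=\varnothing$ has the same probability under both distributions.
\end{enumerate}
\end{lem}

\begin{proof}
Put $t_j=\Delta j^4$ for $j=0,1,\ldots,\Delta$. By Lagrange interpolation, every
univariate polynomial $Q$ of degree at most $\Delta$ satisfies
\begin{equation}\label{eq:lagrange}
Q(1)=\sum_{j=0}^\Delta c_jQ(t_j),\qquad\text{where }
c_j=\prod_{i\neq j}\frac{1-t_i}{t_j-t_i}.
\end{equation}
Note that $c_0>0$. For $j\geq1$, with $i$ ranging over
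$[\Delta]\setminus\{j\}$,
\[
t_j|c_j|\leq\prod_i\frac{i^2}{|i^2-j^2|}\cdot\prod_i\frac{i^2}{i^2+j^2}
\leq\frac{2\,\Delta!\,\Delta!}{(\Delta-j)!\,(\Delta+j)!}\cdot2^{-(j-1)}
\leq4\cdot2^{-j}.
\]
The second step evaluates the first product using
$\prod_i|i-j|=(j-1)!\,(\Delta-j)!$ and $\prod_i(i+j)=(\Delta+j)!/(2j\cdot j!)$,
and bounds by $1/2$ each factor of the second product with $i<j$. Therefore
\begin{equation}\label{eq:sums}
\sum_{j\geq1}t_j|c_j|\leq4,\qquad\sum_{j\geq1}|c_j|\leq\frac4\Delta.
\end{equation}

Taking $Q=1$ in~\eqref{eq:lagrange} shows that the number $C=\sum_{c_j>0}c_j$
equals $1+\sum_{c_j<0}|c_j|$. Under $\lambda_0$, let $|Z|=t_j$ with probability
$c_j/C$ for each $c_j>0$. Under $\lambda_1$, let $|Z|=1$ with probability $1/C$,
and $|Z|=t_j$ with probability $|c_j|/C$ for each $c_j<0$. In both cases, $Z$ is
uniformly random given its size. By~\eqref{eq:lagrange}, $\E Q(|Z|)$ is the same
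under the two distributions whenever $\deg Q\leq\Delta$.

Now (i) and (ii) follow from~\eqref{eq:sums} and $C\geq1$, with $Q(t)=t$
transferring (ii) from $\lambda_0$ to $\lambda_1$. For (iii), take
$Q(t)=\binom{m-t}{|B|}/\binom m{|B|}$.
\end{proof}

\subsection{Norm bounds from noise}

Suppose that a random set avoids any given small set with noticeable
probability. We show that after adding a few random elements, it detects the
norm of every low-degree polynomial.

\begin{lem}\label{lem:norm}
Let $X$ be a random subset of $[N]$ such that
$\Prob[X\cap T=\varnothing]\geq\alpha>0$ whenever $|T|\leq d$. Let $\Xi$ be
independent of $X$ and uniform among the subsets of $[N]$ of size at most $d$.
Then every polynomial $p$ on $\zoo^N$ of degree at most $d$ obeys
\[
\|p\|_\infty\leq\frac6\alpha\,(2N)^{2d}\,\E|p(X\cup\Xi)|.
\]
\end{lem}

\begin{proof}
Write $p(x)=\sum_Vc_V\prod_{v\in V}x_v$, where $c_V=0$ for $|V|>d$. Choose $T$
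of size at most $d$ to maximize $(2N)^{|T|}|c_T|$. Then
$|c_V|\leq(2N)^{|T|-|V|}|c_T|$ for all $V$. Since
$\sum_{V\subseteq[N]}(2N)^{-|V|}=(1+\frac1{2N})^N\leq\sqrt{\mathrm e}$, we get
\begin{equation}\label{eq:sup}
\|p\|_\infty\leq2(2N)^d|c_T|.
\end{equation}
For any $x$ disjoint from $T$, the same estimates give
\[
\Bigl|\sum_{U\subseteq T}(-1)^{|T\setminus U|}p(x\cup U)\Bigr|
=\Bigl|\sum_{V\subseteq x}c_{T\cup V}\Bigr|
\geq(2-\sqrt{\mathrm e})\,|c_T|\geq\frac{|c_T|}3.
\]
Each $U\subseteq T$ is the value of $\Xi$ with probability at least $(2N)^{-d}$.
Hence $\E|p(X\cup\Xi)|\geq\alpha(2N)^{-d}|c_T|/3$. Comparison
with~\eqref{eq:sup} completes the proof.
\end{proof}

\subsection{From small error to smoothness}

\begin{lem}\label{lem:smooth}
Let $f\colon\zoo^N\to\zoo$ and $K\geq1$ be given. Suppose that distributions
$\nu_0,\nu_1$ on $\zoo^N$ satisfy:
\begin{enumerate}
\item $\orth(\nu_0-\nu_1)>d$;
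\item $\|p\|_\infty\leq K\langle\nu_0,|p|\rangle$ for all $p$ of degree at most
$d$;
\item $\nu_1(f^{-1}(0))=0$ and $\nu_0(f^{-1}(1))\leq1/(4K)$.
\end{enumerate}
Then $\degthr(f,1/(16K))>d$.
\end{lem}

\begin{proof}
Write $\nu_0=\nu+\nu'$, where $\nu$ is supported in $f^{-1}(0)$ and $\nu'$ in
$f^{-1}(1)$. For $\deg p\leq d$, properties (ii) and (iii) give
$\|p\|_\infty\leq K\langle\nu,|p|\rangle+\frac14\|p\|_\infty$, and so
$\|p\|_\infty\leq2K\langle\nu,|p|\rangle$. Define
\[
\phi=\nu'-\frac{2^{-N}}{4K}(-1)^f.
\]
Then $\|\phi\|_1\leq1/(2K)$, whence
$|\langle\phi,p\rangle|\leq\langle\nu,|p|\rangle$ for $\deg p\leq d$. By the
Hahn--Banach theorem, this functional on low-degree polynomials extends to all
functions $g$ with the bound $\langle\nu,|g|\rangle$ preserved. In other words,
there is $\phi'$ with $\orth(\phi'-\phi)>d$ and $|\phi'|\leq\nu$ pointwise. Put
\[
\psi=(\nu_0-\nu_1)+(\phi'-\phi)=(\nu+\phi')-\nu_1+\frac{2^{-N}}{4K}(-1)^f.
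\]
The first expression shows that $\orth\psi>d$. In the second, $\nu+\phi'$ is
nonnegative and supported in $f^{-1}(0)$, and $\nu_1$ is supported in
$f^{-1}(1)$. Thus $(-1)^f\psi\geq2^{-N}/(4K)$ and $\|\psi\|_1\leq4$. The
distribution $|\psi|/\|\psi\|_1$ is the required witness.
\end{proof}

\section{The threshold degree of depth-3 circuits}\label{sec:deg}

Sections~\ref{sec:enc}--\ref{sec:amp} develop one round of the encoding.
Section~\ref{sec:iter} iterates it, and Section~\ref{sec:explicit} derives the
explicit circuits. From here on, $r\geq8$ is a fixed integer, the number of
rounds, and $q$ is an integer that is sufficiently large in terms of $r$.
Asymptotic notation refers to $q\to\infty$ with $r$ fixed. Set
\begin{align*}
&\Delta=q^{r+1},\qquad m=\Delta^5,\qquad k=6r^2,\\
&n_j=q^{r^2+j}\quad(j=0,1,\ldots,r),\qquad N=n_r=q^{(r+1)r},\\
&d=\frac{n_0}{qm}=q^{(r+1)(r-6)}.
\end{align*}
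We will repeatedly use that $\log N=o(q)$. Let $\lambda_0,\lambda_1$ be the
distributions of Lemma~\ref{lem:or}.

\subsection{A randomized encoding}\label{sec:enc}

Through Section~\ref{sec:amp}, fix $j\in[r]$ and abbreviate $n=n_{j-1}$ and
$n'=n_j=qn$. A \emph{wiring} is a map $h\colon[n]\times[m]\to[n']^k$. We also
write $h(i,b)$ for the set of entries of that tuple. To encode $y\in\zoo^n$,
draw $Z_i\sim\lambda_{y_i}$ independently for $i\in[n]$ and output
\[
\Enc_h(y)=\bigcup_{i\in[n]}\;\bigcup_{b\in Z_i}h(i,b)\;\subseteq\;[n'].
\]
The corresponding decoder is
\[
\Dec_h(x)=\{i\in[n]:h(i,b)\subseteq x\text{ for some }b\in[m]\}.
\]
Each output bit of $\Dec_h$ is a monotone DNF formula of width at most $k$. For
$T\subseteq[n']$, define
\[
B_i(T)=\{b:h(i,b)\cap T\neq\varnothing\},\qquad I(T)=\{i:|B_i(T)|>\Delta\}.
\]
By independence,
\begin{equation}\label{eq:product}
\Prob[\Enc_h(y)\cap T=\varnothing]
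=\prod_{i=1}^n\;\Prob_{Z\sim\lambda_{y_i}}[Z\cap B_i(T)=\varnothing].
\end{equation}
Lemma~\ref{lem:or}(iii) shows that the $i$th factor does not depend on $y_i$
unless $i\in I(T)$.

\subsection{Properties of a random wiring}

We first show that $I(T)$ is much smaller than $T$.

\begin{lem}\label{lem:expand}
With probability $1-o(1)$, a uniformly random wiring satisfies:
\begin{enumerate}
\item $|I(T)|\leq|T|/q^r$ for all $T$ with $|T|\leq d$;
\item $\sum_i|B_i(T)|\leq m|T|$ for all $T$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $T$ with $|T|\leq d$. Each tuple meets $T$ with probability at most
$kd/n'$, independently of the others. The events $i\in I(T)$ are therefore
independent, and each has probability at most
\[
\binom m\Delta\Bigl(\frac{kd}{n'}\Bigr)^\Delta
\leq\Bigl(\frac k{q^2}\Bigr)^\Delta\leq2^{-\Delta}.
\]
If (i) fails, then for some $a\geq1$ there is a set $T$ of size at most
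$\min\{d,aq^r\}$ such that $I(T)$ has $a$ elements. By the union bound over $a$,
$T$, and these elements, this has probability at most
\[
\sum_{a\geq1}\bigl((N+1)^{q^r}\cdot N\cdot2^{-\Delta}\bigr)^a=o(1),
\]
since $\Delta=q\cdot q^r$ and $\log N=o(q)$.

(ii) A fixed $v\in[n']$ lies in at most $nmk/n'\leq m/6$ tuples in expectation.
By~\eqref{eq:upper}, with probability at least $1-N2^{-m}$ every $v$ lies in at
most $m$ tuples. This implies~(ii).
\end{proof}

Next, we bound the number of false ones in the decoder's output. Say that
$x\subseteq[n']$ is \emph{$\sigma$-safe for $y$} if
\[
|\Dec_h(x\cup E)\setminus y|\leq2\sigma\qquad
\text{for all }E\subseteq[n']\text{ with }|E|\leq\sigma.
\]

\begin{lem}\label{lem:safe}
Fix $y\in\zoo^n$ and an integer $\sigma$ with $n_0/q\leq\sigma\leq n_0$. Over a
uniformly random wiring $h$ and the randomness of the encoder, $\Enc_h(y)$ is
$\sigma$-safe for $y$ except with probability at most $3\cdot2^{-qd}$.
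\end{lem}

\begin{proof}
The sets $Z_1,\ldots,Z_n$ are independent of $h$. Call a pair $(i,b)$
\emph{planted} if $b\in Z_i$. We exclude three events, each of probability at
most $2^{-qd}$. Observe that $n/m\geq qd$ and $\sigma\geq qd$.

\smallskip
\textsc{Step 1: Planted pairs.} The variables $|Z_i|/m$ lie in $[0,1]$, and
their sum has expectation at most $4n/m$. By~\eqref{eq:upper}, there are at most
$24n$ planted pairs, except with probability $2^{-24n/m}$.

\smallskip
\textsc{Step 2: Errors of the gadget.} The number of $i\notin y$ with
$Z_i\neq\varnothing$ has expectation at most
$4n/\Delta\leq4n_0/q^2\leq\sigma/6$. By~\eqref{eq:upper}, this number is at most
$\sigma$, except with probability $2^{-\sigma}$.

\smallskip
\textsc{Step 3: Accidental tuples.} Condition on any $Z_1,\ldots,Z_n$ with at
most $24n$ planted pairs, and on the values of $h$ at those pairs. This
determines $x=\Enc_h(y)$. The remaining tuples are still independent and
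uniform. For a fixed $E$ with $|E|\leq\sigma$, we have
$|x\cup E|\leq25kn\leq n'/\sqrt q$. So each remaining tuple lies inside
$x\cup E$ with probability at most $q^{-k/2}=q^{-3r^2}$. The probability that
some such $E$ puts $\sigma$ or more of them inside $x\cup E$ is at most
\[
\bigl((N+1)\cdot Nm\cdot q^{-3r^2}\bigr)^\sigma\leq2^{-\sigma},
\]
because $N^2m=q^{2r^2+7r+5}\leq q^{3r^2-3}$ for $r\geq8$.

\smallskip
Every $i\in\Dec_h(x\cup E)\setminus y$ either has $Z_i\neq\varnothing$ or owns
an unplanted tuple inside $x\cup E$. Outside the three events, there are at most
$\sigma$ indices of each kind.
\end{proof}

\subsection{An amplification theorem}\label{sec:amp}

We now collect the guarantees of one round.

\begin{thm}\label{thm:round}
Let $Y$ be a random subset of $[n]$, and let $\sigma$ be an integer with
$n_0/q\leq\sigma\leq n_0$. There is a wiring $h$ such that:
\begin{enumerate}
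\item $\Dec_h(\Enc_h(y))\supseteq y$ with probability $1$, for every $y$;
\item for every polynomial $p$ of degree at most $d$, the function
$y\mapsto\E p(\Enc_h(y))$ on $\zoo^n$ has degree at most $q^{-r}\deg p$;
\item for $|T|\leq d$, one has $|I(T)|\leq|T|/2$ and
\[
\Prob[\Enc_h(Y)\cap T=\varnothing]\geq2^{-8|T|}\Prob[Y\cap I(T)=\varnothing];
\]
\item $\Enc_h(Y)$ is $\sigma$-safe for $Y$ except with probability at most
$6\cdot2^{-qd}$.
\end{enumerate}
\end{thm}

\begin{proof}
Average Lemma~\ref{lem:safe} over $Y$. By Markov's inequality, at least half of
all wirings satisfy~(iv). Fix one that also satisfies both conclusions of
Lemma~\ref{lem:expand}. Property (i) holds because $\lambda_1(\varnothing)=0$.

For (ii), write $p$ as a linear combination of the products
$\prod_{v\in T}(1-x_v)$ with $|T|\leq\deg p$. The expectation of such a product
is~\eqref{eq:product}. It depends on at most $|I(T)|\leq|T|/q^r$ bits of $y$,
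and so has at most that degree.

For (iii), suppose that $y\cap I(T)=\varnothing$. Then~\eqref{eq:product} equals
$\prod_i(1-\epsilon_i)$, where $\epsilon_i$ is the probability that
$Z\sim\lambda_0$ meets $B_i(T)$. Lemma~\ref{lem:or} gives $\epsilon_i\leq1/2$
and, by symmetry, $\epsilon_i\leq4|B_i(T)|/m$. Hence
$\sum_i\epsilon_i\leq4|T|$ by Lemma~\ref{lem:expand}(ii). As
$1-\epsilon\geq4^{-\epsilon}$ on $[0,1/2]$, the product is at least $2^{-8|T|}$.
\end{proof}

\subsection{The smooth threshold degree of depth-3 circuits}\label{sec:iter}

Given wirings $h_j\colon[n_{j-1}]\times[m]\to[n_j]^k$ for $j=1,\ldots,r$, define
$f\colon\zoo^N\to\zoo$ by
\begin{equation}\label{eq:f}
f(x)=1\quad\Longleftrightarrow\quad
\Dec_{h_1}(\Dec_{h_2}(\cdots\Dec_{h_r}(x)\cdots))=[n_0].
\end{equation}
By Fact~\ref{fact:subst}, $f$ is a conjunction of $n_0$ monotone DNF formulas of
width at most $k^r$. All our results derive from the next theorem.

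\begin{thm}\label{thm:core}
There are wirings $h_1,\ldots,h_r$ for which $\degthr(f,N^{-3d})>d$.
\end{thm}

\begin{proof}
Put $\sigma_j=2^{r-j}n_0/q$ for $j=0,1,\ldots,r$, so that
$d\leq n_0/q\leq\sigma_j<n_0$. Let $X_0=\varnothing$. For $j=1,\ldots,r$ in
turn, let $h_j$ be the wiring of Theorem~\ref{thm:round} for $Y=X_{j-1}$ and
$\sigma=\sigma_j$, and define the random set $X_j=\Enc_{h_j}(X_{j-1})$. With the
same wirings, let $X_0'=[n_0]$ and $X_j'=\Enc_{h_j}(X_{j-1}')$. Let $\Xi$ be an
independent uniformly random subset of $[N]$ of size at most $d$. Denote by
$\nu_0$ and $\nu_1$ the distributions of $X_r\cup\Xi$ and $X_r'\cup\Xi$,
respectively. We verify the hypotheses of Lemma~\ref{lem:smooth} with
$K=N^{3d}/16$.

\smallskip
\textsc{Step 1: Orthogonality.} Let $\deg p\leq d$. The function
$x\mapsto\E p(x\cup\Xi)$ also has degree at most $d$. Apply
Theorem~\ref{thm:round}(ii) to $h_r,\ldots,h_1$ in this order. It shows that the
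expected value of $p$ at the end of the process, as a function of the starting
set, has degree at most $d/q^{r^2}<1$. That function is thus constant, and
$\langle\nu_0,p\rangle=\langle\nu_1,p\rangle$.

\smallskip
\textsc{Step 2: The norm bound.} We claim that
$\Prob[X_j\cap T=\varnothing]\geq2^{-16|T|}$ for $|T|\leq d$. This is trivial
for $j=0$. For $j\geq1$, Theorem~\ref{thm:round}(iii) and induction bound the
probability from below by $2^{-8|T|}\cdot2^{-16|T|/2}$. Lemma~\ref{lem:norm} now
gives, for $\deg p\leq d$,
\[
\|p\|_\infty\leq6\cdot2^{16d}(2N)^{2d}\langle\nu_0,|p|\rangle
\leq K\langle\nu_0,|p|\rangle.
\]

\smallskip
\textsc{Step 3: The error.} The decoders are monotone, so
Theorem~\ref{thm:round}(i) implies that $f(X_r'\cup\Xi)=1$ always.

By Theorem~\ref{thm:round}(iv), each $X_j$ is $\sigma_j$-safe for $X_{j-1}$,
except with total probability at most $6r\cdot2^{-qd}$. This is at most
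$1/(4K)$ because $\log N=o(q)$. Assume that all $r$ sets are safe, and put
$Y_r=X_r\cup\Xi$ and $Y_{j-1}=\Dec_{h_j}(Y_j)$. Then
$|Y_r\setminus X_r|\leq d\leq\sigma_r$. If $|Y_j\setminus X_j|\leq\sigma_j$,
then safety with $E=Y_j\setminus X_j$, along with monotonicity, gives
$|Y_{j-1}\setminus X_{j-1}|\leq2\sigma_j=\sigma_{j-1}$. Consequently
$|Y_0|\leq\sigma_0<n_0$, and $f(X_r\cup\Xi)=0$.

\smallskip
Lemma~\ref{lem:smooth} applies and proves the theorem.
\end{proof}

\subsection{Threshold degree and discrepancy of explicit circuits}
\label{sec:explicit}

The wirings have a short description, so we can afford to make them part of the
input.

\begin{lem}\label{lem:universal}
There is an explicit monotone AND-OR-AND circuit $f^*(x,\tau)$ of size
$N^{O(1)}$ and bottom fan-in $O(1)$, where $x$ has $N$ bits and $\tau$ has
$O(Nm)$ bits, with the following property. For any wirings $h_1,\ldots,h_r$,
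some value of $\tau$ makes $f^*(\cdot,\tau)$ equal to the function
in~\eqref{eq:f}.
\end{lem}

\begin{proof}
Identify each $v\in[n_j]$ with a string of digits
$(v_1,\ldots,v_{r^2+j})\in[q]^{r^2+j}$. Introduce a variable
$\tau_{j,i,b,u,e,c}$ for all $j\in[r]$, $i\in[n_{j-1}]$, $b\in[m]$, $u\in[k]$,
$e\in[r^2+j]$, and $c\in[q]$. There are $O(Nm)$ of these variables. Define
$g_{r,v}=x_v$ and, for $j=r,\ldots,1$,
\[
g_{j-1,i}=\bigvee_{b\in[m]}\;\bigwedge_{u\in[k]}\;\bigvee_{v\in[n_j]}
\Bigl(g_{j,v}\wedge\bigwedge_{e\in[r^2+j]}\tau_{j,i,b,u,e,v_e}\Bigr).
\]
Let $f^*=\bigwedge_{i\in[n_0]}g_{0,i}$. The formulas $g_{0,i}$ have constant
depth, and their AND gates have constant fan-in. By Fact~\ref{fact:subst}, they
can be expanded in polynomial time into monotone DNF formulas of constant width.

Given wirings, set $\tau_{j,i,b,u,e,c}=1$ if and only if the $e$th digit of the
$u$th entry of $h_j(i,b)$ is $c$. Then
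$(g_{j-1,i})_i=\Dec_{h_j}((g_{j,v})_v)$ for every $j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-deg}]
Fixing variables cannot increase threshold degree. Hence $\degthr(f^*)>d$ by
Theorem~\ref{thm:core} and Lemma~\ref{lem:universal}. The circuit has $O(Nm)$
variables, where $Nm=q^{(r+1)(r+5)}$, and
\begin{equation}\label{eq:exponent}
d=(Nm)^{1-\frac{11}{r+5}}.
\end{equation}
Fix $r\geq\max\{8,11/\delta\}$. Given a large $n$, take the largest $q$ for
which $f^*$ has at most $n$ variables, and pad with unused variables. Then
$Nm=\Omega(n)$, and so $d=\Omega(n^{1-\delta})$. For the finitely many remaining
$n$, let $f_n(x)=x_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-disc}]
Let $M=\lceil2c2^\ell\ell\rceil^2$, with $c$ as in Theorem~\ref{thm:multiparty}.
If $n<M$, the claimed bounds are trivial for $F=\mathrm{AND}_\ell$. Otherwise,
take $F=f_{\lfloor n/M\rfloor}\circ\mathrm{OR}_M\circ\mathrm{AND}_\ell$, with
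$f_{\lfloor n/M\rfloor}$ from Theorem~\ref{thm:main-deg}. Then
$\disc(F)\leq2^{-\degthr(f_{\lfloor n/M\rfloor})/2}$, which gives both bounds.
Each term of constant width $w$ in $f_{\lfloor n/M\rfloor}$ expands into
$M^w\leq n^w$ terms of width $w\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main-dns}]
Krause and Pudl\'ak~\cite[Proposition~2.1]{KP} proved that for any function $f$,
the function
$g(x,y,z)=f(\ldots,(\overline{z_i}\wedge x_i)\vee(z_i\wedge y_i),\ldots)$ has
$\dns(g)\geq2^{\degthr(f)}$. Apply this to $f_{\lfloor n/3\rfloor}$ from
Theorem~\ref{thm:main-deg}, and use Fact~\ref{fact:subst}.
\end{proof}

\section{The sign-rank of depth-3 circuits}

We keep the notation of Section~\ref{sec:deg}, and let $f$ be the function from
Theorem~\ref{thm:core}. Its smoothness parameter $N^{-3d}$ is too small for a
direct use of Theorem~\ref{thm:pattern} with short blocks. We therefore first
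raise the degree by Proposition~\ref{prop:linear}, which leaves the smoothness
unchanged.

\subsection{Circuits of polynomial size}

\begin{proof}[Proof of Theorem~\ref{thm:main-rank}]
Let $t=6(r^2+r)+2$, and partition $[tN]$ into blocks $J_1,\ldots,J_N$ of size
$t$. Let $A\colon\mathbb F_2^{tN}\to\mathbb F_2^N$ output the parities of the
blocks. Then $|A^{\mathsf T}S|=t|S|$, and Proposition~\ref{prop:linear} gives
$\degthr(f\circ A,N^{-3d})\geq td$. By Theorem~\ref{thm:pattern}, the
$q$-pattern matrix of $f\circ A$ has sign-rank at least
\begin{equation}\label{eq:rank}
N^{-3d}q^{td/2}=q^d.
\end{equation}

It remains to embed this matrix in a depth-$3$ circuit. For $e\in[tN]$,
$u\in[q]$, and $c\in\zoo$, give Alice a variable $\alpha_{e,u,c}$ and Bob a
variable $\beta_{e,u,c}$. Alice also receives the variables $\tau$ of
Lemma~\ref{lem:universal}. For $v\in[N]$, let
\[
G_v=\bigvee\;\bigwedge_{e\in J_v}(\alpha_{e,u_e,c_e}\wedge\beta_{e,u_e,c_e'}),
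\]
where the disjunction is over all $(u_e,c_e,c_e')_{e\in J_v}$ with
$\bigoplus_e(c_e\oplus c_e')=1$. Define $F=f^*(G_1,\ldots,G_N,\tau)$. Each $G_v$
is a monotone DNF formula of width $2t$. By Fact~\ref{fact:subst}, $F$ is an
explicit monotone AND-OR-AND circuit of polynomial size and constant bottom
fan-in. It has $O(Nm)$ variables.

Fix $\tau$ so that $f^*(\cdot,\tau)=f$. Represent a row $a$ of the pattern
matrix by setting $\alpha_{e,u,c}=1$ exactly when $a_{e,u}=c$. Represent a
column $(s,z)$ by setting $\beta_{e,u,c}=1$ exactly when $(u,c)=(s_e,z_e)$. On
these inputs, $G_v=\bigoplus_{e\in J_v}(a_{e,s_e}\oplus z_e)$. Thus the pattern
matrix is a submatrix of $[(-1)^F]$, and $\srank(F)\geq q^d$ by~\eqref{eq:rank}.
In view of~\eqref{eq:exponent}, choosing $r$ and $q$ as in the proof of
Theorem~\ref{thm:main-deg} and padding completes the proof.
\end{proof}

\subsection{Linear bounds at subexponential size}

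We now replace the disjoint parities by overlapping ones, namely the checks of a
random low-density code.

\begin{proof}[Proof of Theorem~\ref{thm:main-linear}]
Fix $r\geq\max\{8,6/\delta\}$, so that $N/d=N^{6/r}\leq N^\delta$. Let $B$ be an
$N\times20N$ matrix over $\mathbb F_2$ whose entries are independently $1$ with
probability $1/d$. For a fixed $S$ with $|S|\geq d$, the coordinates of
$B^{\mathsf T}S$ are independent, and each is $1$ with probability
\[
\frac{1-(1-2/d)^{|S|}}2\geq\frac{1-\mathrm e^{-2}}2>0.4.
\]
By~\eqref{eq:lower}, $|B^{\mathsf T}S|\geq N$ except with probability
$\mathrm e^{-N}$. By~\eqref{eq:upper}, a given row of $B$ has at most $120N/d$
ones except with probability $2^{-120N/d}$. The union bound yields a matrix $B$
for which these conclusions hold for all such $S$ and all rows.

The map $A=[\,I\;\;B\,]\colon\mathbb F_2^{21N}\to\mathbb F_2^N$ is surjective,
and Proposition~\ref{prop:linear} gives
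\[
\degthr(f\circ A)\geq\degthr(f\circ A,N^{-3d})\geq N.
\]
By Theorem~\ref{thm:pattern}, the $2$-pattern matrix of $f\circ A$ has sign-rank
at least $N^{-3d}2^{N/2}=2^{\Omega(N)}$. View this matrix as a two-party
function with $42N$ bits per party. Each of the $21N$ inputs to $A$ then depends
on four of those bits.

Both for $f\circ A$ and for the two-party function, each term of $f$ becomes a
function of $O(N/d)$ variables. It can therefore be written as a DNF formula of
width $O(N^\delta)$ with $2^{O(N^\delta)}$ terms. Merging OR gates gives
AND-OR-AND circuits of the stated size and bottom fan-in. Finally, for a given
large $n$, take the largest $q$ with $42N\leq n$ and pad. Then $N=\Omega(n)$.
\end{proof}

\end{document}
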